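\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Dl}{\mathbf D}
\newcommand{\Uu}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title[Graph distances in two-valued sets]{Graph distances in two-valued sets of the 2D Gaussian free field: critical scaling and the CLE$_4$ metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The loops of the two-valued set $\Aa_{-a,b}$ of the Gaussian free field form a graph, in which two loops are adjacent when they touch. Aru and Sep\'ulveda showed that this graph is connected when $a+b<4\lambda$ and has no edges when $a+b\geq 4\lambda$. We describe the transition.

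Multiplied by $4\lambda-a-b$, the graph distance between the loops around two given points has an exponential tail, uniformly over the connected phase. It converges in every $L^p$ as $(a,b)$ tends to any point of the critical line $a+b=4\lambda$. The limit is a conformally invariant metric, determined by the critical set. At $a=b=2\lambda$ we identify it with the CLE$_4$ metric of Kammerer, Kavvadias, Miller and Tian. This proves a conjecture of Aru and Sep\'ulveda.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a zero boundary Gaussian free field (GFF) in the unit disk $\D$, and let $2\lambda$ be its height gap. For $a,b>0$ with $a+b\geq2\lambda$, the two-valued set $\Aa_{-a,b}$ of \cite{ASW} plays for $\Gamma$ the role that the exit time of $[-a,b]$ plays for Brownian motion. In each component of its complement the field has a constant boundary value, $-a$ or $b$. The boundaries of these components are called loops.

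Join two loops by an edge when they intersect. The main theorem of Aru and Sep\'ulveda \cite[Theorem 4.1]{AS} says that the resulting graph $G_p$ is connected if $a+b<4\lambda$ and has no edges if $a+b\geq4\lambda$. The critical line $a+b=4\lambda$ contains the point $a=b=2\lambda$, where the loops form a CLE$_4$.

This theorem does not say how connectivity is lost. For $a=2\lambda$ and $b\uparrow 2\lambda$, it is shown in \cite{AS} that the rescaled distances to the \emph{boundary} approximate the discovery times in the uniform exploration of CLE$_4$ of Werner and Wu \cite{WeWu}. The last section of \cite{AS} conjectures that the rescaled distances between \emph{pairs of loops} converge too, to a conformally invariant metric on CLE$_4$.

A candidate for the limit is now available. Kammerer, Kavvadias, Miller and Tian \cite{K1,K2,K3} have constructed a conformally invariant geodesic metric on the loops of CLE$_4$, which had also been obtained in unpublished work of Sheffield, Watson and Wu. They characterise it by axioms, prove that it is determined by the loops, and show that it is the limit in law of the rescaled graph distance of CLE$_\kappa$ as $\kappa\downarrow4$. Convergence for two-valued sets is not a formal consequence, since the axioms would have to be checked for the subsequential limits. For CLE$_\kappa$, this check is the main difficulty of \cite{K1}. As far as we know, the conjecture of \cite{AS} has remained open, and the other points of the critical line have not been considered.

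\subsection{An overview of results}
Write $d_{a,b}(z,w)$ for the distance in $G_p(\Aa_{-a,b})$ between the loops surrounding $z$ and $w$, and put
\[r=r(a,b)=\frac{4\lambda-a-b}{2\lambda}.\]
Any metric on loops is viewed in the same way as a function of pairs of points.

\begin{thm}\label{main}
Fix $z,w\in\D$.
\begin{enumerate}
\item There are $c,C>0$, depending only on $z$ and $w$, such that whenever $2\lambda<a+b<4\lambda$,
\[\P\big(r\,d_{a,b}(z,w)>t\big)\leq Ce^{-ct}\qquad\text{for all }t\geq0.\]
\item Let $a_0,b_0>0$ with $a_0+b_0=4\lambda$. There is a metric $\Dl_{a_0,b_0}$ on the loops of $\Aa_{-a_0,b_0}$, which is a conformally invariant measurable function of this set without its labels, such that
\[r\,d_{a,b}(z,w)\longrightarrow\Dl_{a_0,b_0}(z,w)\qquad\text{in $L^p$ for every $p<\infty$}\]
as $(a,b)\to(a_0,b_0)$ with $a+b<4\lambda$.
\item The metric $\Dl_{2\lambda,2\lambda}$ is the CLE$_4$ metric $\Dd$ of \cite{K1,K2,K3}.
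\end{enumerate}
\end{thm}

All the sets here belong to the same field, and the critical point may be approached from any direction in the connected phase. The conjecture of \cite{AS} is the case $a=2\lambda$, $b\uparrow2\lambda$.

The proof also gives a formula for $\Dd$. Let $T(x)$ be the time at which the uniform exploration reaches the point $x$.

\begin{cor}\label{formula}
Almost surely, for all loops $\ell,\ell'$ of a CLE$_4$, the distance $\Dd(\ell,\ell')$ is the minimum of the total variation of $T\circ\gamma$ over the continuous curves $\gamma$ in $\D$ from $\ell$ to $\ell'$ along which $T$ is finite and continuous.
\end{cor}

This complements the result of \cite{K3} that geodesics can be approximated by pieces of geodesics to the boundary, which we do not use.

The main new ingredient is a superadditivity property. Following \cite{WaWu,AS}, one can realise $\Aa_{-a,b}$ in law by observing the uniform exploration along an arithmetic progression of times with step $r$. This is a version of the L\'evy transform studied on metric graphs in \cite{LW}. When the progression is split into $k$ progressions of step $kr$, we show that the fine distance is at least the sum of the $k$ coarse distances. Convergence then follows from a Fekete-type argument and from the reverse martingale behind Jessen's theorem on Riemann sums \cite{Je}. From \cite{K1,K2,K3}, part (2) uses only that CLE$_4$ determines its uniform exploration. For part (3) we compare the two metrics directly, rather than checking the axioms. Away from $a_0=b_0$ our description of the limit in terms of $\Dd$ is only partial, see Remark \ref{other}.

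Section 2 contains the preliminaries and Section 3 the superadditivity. Parts (1) and (2) are proved in Section 4, and part (3) in Section 5.

\section{Preliminaries on two-valued sets and the CLE$_4$ metric}

\emph{From now on the field is normalised so that $2\lambda=1$.} Thus $r=2-a-b$. We identify a loop with the closed Jordan domain that it bounds. A \emph{chain} is a finite sequence of loops, each of which meets the next. The points $z,w$ are fixed and often omitted. ``With high probability'' means with probability tending to one.

Our local sets \cite{SS} are functions of the field, contain $\partial\D$ and are connected. A BTLS is a thin local set with bounded harmonic function. For a component $O$ of its complement, $\Gamma^O$ denotes the zero boundary GFF in $O$. If the harmonic function is constant in $O$, its value is the \emph{label} of $O$.

\subsection{Two-valued sets}
The first two items below are from \cite{ASW}. The others are from \cite[Sections 3 and 4]{AS}.

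\begin{prop}\label{tvs}
Let $a,b>0$ with $a+b\geq1$.
\begin{enumerate}
\item $\Aa_{-a,b}$ is the unique thin local set with labels in $\{-a,b\}$. It increases with $a$ and $b$. The loop containing $0$ has label $b$ with probability $a/(a+b)$. Minus the logarithm of its conformal radius is distributed as a fixed multiple of the Brownian exit time of $[-a,b]$.
\item The loops of $\Aa_{-1,1}$ form a CLE$_4$. Given the loops, the labels are independent fair signs.
\item A loop of $\Aa_{-a,b}$ labelled $-a$ is a loop of $\Aa_{-a,b'}$ for $b'\geq b$. It meets $\partial\D$ if and only if $a<1$ and it is a loop of $\Aa_{-a,1-a}$. The symmetric statement holds for the label $b$.
\item Distinct loops with the same label are disjoint. If $a+b\leq2$, then for each $\eps>0$ only finitely many loops have diameter larger than $\eps$.
\item If $a+b=1$, all loops meet $\partial\D$, and the set is the closed union of the boundaries of the loops with either one of the two labels.
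\end{enumerate}
\end{prop}

The sets in (5) are called arc loop ensembles (ALE). By (4) and (5), a compact subset of $\D$ meets finitely many loops of an ALE, and each point of the ALE in $\D$ lies on a loop of each label.

By (1), the loops of $\Aa_{-a_0+\eps,b_0-\eps}$ and $\Aa_{-a_0-\eps,b_0+\eps}$ around a given point are nested, and the ratio of their conformal radii tends to $1$ as $\eps\to0$. Hence, for the Hausdorff distance,
\begin{equation}\label{cont}
\Aa_{-a,b}\to\Aa_{-a_0,b_0}\quad\text{in probability as }(a,b)\to(a_0,b_0).
\end{equation}

\begin{lemma}\label{restrict}
Let $1<a+b<2$ and let $B$ be a BTLS all of whose complementary components have a label. In each component $O$ with label $c\in(-a,b)$ explore $\Aa_{-a-c,b-c}(\Gamma^O)$, and let $\hat A$ be the closed union of these sets with $B$. Then $\Aa_{-a,b}\subset\hat A$. In particular, if $z,w$ lie in such a component $O$, then
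\[d_{a,b}(\Gamma;z,w)\leq d_{a+c,b-c}(\Gamma^O;z,w).\]
\end{lemma}

\begin{proof}
This is the argument for uniqueness in \cite{ASW}. The set $\hat A$ is a BTLS, as in \cite[Remark 3.3]{AS}, and it has no label in $(-a,b)$. The construction of $\Aa_{-a,b}$ recalled in Section \ref{cells} uses only level lines whose two boundary values lie in $[-a,b]$. By \cite[Lemma 2.7]{AS}, a level line does not enter a complementary component of a BTLS unless the label is strictly between these two values. Apply this to the level lines one after the other, each in the domain where it is drawn. The inequality follows because every loop of $\hat A$ is contained in a loop of $\Aa_{-a,b}$.
\end{proof}

\subsection{Small changes of the boundary value}
We recall two standard consequences of Lusin's theorem.

\begin{lemma}\label{lusin}
Let $\xi$ take values in a Polish space and let $F$ be a measurable map from this space to a separable metric space.
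\begin{enumerate}
\item If each $\xi_n$ has the law of $\xi$ and $\xi_n\to\xi$ in probability, then $F(\xi_n)\to F(\xi)$ in probability.
\item If $(\xi,\zeta_n)\to(\xi,F(\xi))$ in law, then $\zeta_n\to F(\xi)$ in probability.
\end{enumerate}
\end{lemma}

We mostly use (1) in the following situation. Let $O_n$ be the component containing $0$ of the complement of a BTLS. Suppose that its label tends to $0$ and its conformal radius to $1$, in probability. Let $\phi_n:O_n\to\D$ be the conformal map normalised at $0$. Then $\phi_n$ tends to the identity locally uniformly, in probability. Therefore
\begin{equation}\label{fields}
\Gamma_n:=\Gamma^{O_n}\circ\phi_n^{-1}\ \text{ is a GFF in $\D$, and $\Gamma_n\to\Gamma$ in probability.}
\end{equation}
Moreover, with high probability $z$ and $\phi_n(z)$ lie in the same loop of $\Aa_{-2,2}(\Gamma_n)$, and hence of any smaller two-valued set.

\begin{lemma}\label{shift}
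Let $(a_n,b_n)$ and $(a_n',b_n')$ tend to the same point of the critical line, with $a_n+b_n=a_n'+b_n'=2-r_n<2$. Let $\Phi\geq0$ be bounded and measurable, and let $\varphi\geq0$ be bounded and non-decreasing. Then
\[\E\big[\Phi(\Gamma)\varphi(r_nd_{a_n,b_n})\big]-\E\big[\Phi(\Gamma)\varphi(r_nd_{a_n',b_n'})\big]\to0.\]
\end{lemma}

\begin{proof}
Put $c_n=b_n-b_n'$, which we may assume is non-zero. Let $O_n$ be the component containing $0$ for the ALE that has $c_n$ as one of its labels. Since $c_n\to0$, Proposition \ref{tvs}(1) shows that $O_n$ has label $c_n$ with high probability and that \eqref{fields} applies. By Lemma \ref{restrict}, with high probability $d_{a_n,b_n}(\Gamma)\leq d_{a_n',b_n'}(\Gamma_n)$. By Lemma \ref{lusin}, $\Phi(\Gamma_n)\to\Phi(\Gamma)$ in probability. So the upper limit of the difference is at most $0$. Now exchange the two sequences.
\end{proof}

\subsection{Labelled CLE$_4$ and the CLE$_4$ metric}
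A \emph{labelled CLE$_4$} is a CLE$_4$ $\Lambda$ together with the times $t_\ell$ at which the uniform exploration of \cite{WeWu} discovers its loops. Time is normalised so that the loop containing $0$ has an exponential time of mean one. Let $\Bb_s$ be the closed union of $\partial\D$ and the loops with $t_\ell\leq s$. Put $T(x)=\inf\{s:x\in\Bb_s\}$, a lower semicontinuous function. We call the components of $\D\setminus\Bb_s$ the \emph{$s$-domains}. We need two facts.
\begin{enumerate}[(L1)]
\item Given the exploration up to time $s$, the loops in the different $s$-domains, with times $t_\ell-s$, are independent labelled CLE$_4$.
\item For $0<s<1$, the family of $s$-domains whose closure meets $\partial\D$ has the law of the family of components labelled $-s$ of $\D\setminus\Aa_{-s,1-s}$.
\end{enumerate}
The first is the Markov property of the exploration. The second is contained in the proof of \cite[Lemma 6.13]{AS}, and we recall why. In the coupling with a GFF of \cite{WaWu} and \cite[Section 6.1]{AS}, the exploration up to time $s$ is a BTLS with label $1-t_\ell$ in each discovered loop and $-s$ in each $s$-domain. Complete it to $\Aa_{-s,1}$ inside the discovered loops. No new loop meets $\partial\D$, so Proposition \ref{tvs}(3) gives (L2).

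For a simply connected domain $U\Subset\D$, write $U^c=\overline\D\setminus U$, and let $U^\star$ be the open set obtained by removing from $U$ the loops of $\Lambda$ that are not contained in $U$.

Given a metric $\Dd$ on $\Lambda$, let $\Bb_t(\ell)$ be the closed union of the loops at distance at most $t$ from $\ell$. For a closed set $F$, put $\Dd(\ell,F)=\inf\{t:\Bb_t(\ell)\cap F\neq\emptyset\}$, and let $\Bb_t(F)$ be the closed union of $F$ and the loops with $\Dd(\ell,F)\leq t$. The following collects what we use from \cite[Section 1.3]{K1}, \cite[Section 1.4]{K2} and \cite[Section 1.4]{K3}.

\begin{thm}[Kammerer, Kavvadias, Miller, Tian]
For each simply connected domain $V\neq\C$ there is a metric $\Dd^V$ on the loops of a CLE$_4$ in $V$, which is a conformally invariant measurable function of the loops. The metric $\Dd=\Dd^\D$ has the following properties.
\begin{enumerate}[(M1)]
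\item The times $t_\ell=\Dd(\ell,\partial\D)$ make $\Lambda$ a labelled CLE$_4$.
\item The balls $\Bb_t(\ell)$ are connected, and right-continuous in $t$ for the Hausdorff distance. If $\Bb_t(\ell)\cap\Bb_s(\ell')\neq\emptyset$, then $\Dd(\ell,\ell')\leq s+t$. The same holds with a fixed boundary arc, and hence with $\partial\D$, in place of $\ell$.
\item Fix a simply connected $U$. Condition on the loops not contained in $U$, and on the balls around them up to the time they reach $\partial U^\star$. Then the restrictions of $\Lambda$ to the components $V$ of $U^\star$ are independent CLE$_4$. On the loops in $V$ we have $\Dd\leq\Dd^V$, and the two metrics have the same balls around $\ell\subset V$ for radii less than $\Dd(\ell,\partial V)$.
\item Any two loops $\ell,\ell'$ are joined by a continuous curve $\gamma:[0,1]\to\D$ such that $\sum_i\Dd(\ell_{i-1},\ell_i)\leq\Dd(\ell,\ell')$ whenever $\gamma$ visits $\ell_0,\dots,\ell_n$ in this order. The distances from $\ell$ to the visited loops are dense in $[0,\Dd(\ell,\ell')]$. The part of $\gamma$ that lies on no loop has Hausdorff dimension zero.
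\end{enumerate}
\end{thm}

By (M1), the times of a labelled CLE$_4$ are a function of its loops. By (M2), a ball contains every loop that it meets. So a ball around $\ell\subset V$ reaches $\partial V$ exactly when it reaches $U^c$. Writing $t^V_\ell=\Dd^V(\ell,\partial V)$, we get from (M3) that
\begin{equation}\label{loc}
\Dd(\ell,U^c)=t_\ell^V\qquad\text{for every loop $\ell$ in a component $V$ of $U^\star$.}
\end{equation}
Thus the components of $\D\setminus\Bb_\eta(U^c)$ are the $\eta$-domains of the various $V$. By (M2), their union increases to $U^\star$ as $\eta\downarrow0$.

\section{Superadditivity of the graph distance}

Fix $\theta,r\in(0,1)$ and put
\[b=1-\theta,\qquad a=1+\theta-r.\]
Up to replacing $\Gamma$ by $-\Gamma$, every pair with $1<a+b<2$ has this form. Write $A(\theta,r)=\Aa_{-a,b}$ and $d(\theta,r)=d_{a,b}(z,w)$. The case $A_r:=A(r,r)=\Aa_{-1,1-r}$ plays a special role.

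\subsection{Two realisations of a two-valued set}\label{cells}
The following constructions extend those of \cite[Section 6.2]{AS}, where $\theta=r$. Each produces nested Jordan domains that we call \emph{cells}. The only cell of order $0$ is $\D$.

\emph{The field realisation.} Explore the ALE with labels $b-1$ and $b$. In each component labelled $b-1$, explore the ALE that leads to the labels $-a$ and $1-a$. In each component labelled $1-a$, explore the ALE that leads to $b-1$ and $b$, and so on. The components labelled $b-1$ or $1-a$ found at step $j$ are the cells of order $j$. Those labelled $b$ or $-a$ are the \emph{loops of generation $j$}.

Up to a change of sign, every step after the first is a copy of $\Aa_{-r,1-r}$ in which the new cells are the components labelled $-r$. A given point of a cell lies in a new cell with probability $1-r$, so it eventually lies in a loop. By uniqueness, the closed union of the boundaries of the cells is $A(\theta,r)$.

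Every cell of positive order carries a copy of $A_r$. By \cite[Proposition 6.10]{AS},
\begin{equation}\label{gen}
\text{in $A_r$, the generation of $P$ is the least number of loops in a chain from $P$ to $\partial\D$.}
\end{equation}
In particular, if $O$ is a cell of order $j\geq1$, a loop in $\overline O$ that meets $\partial O$ has generation $j+1$.

\emph{The labelled realisation.} Take a labelled CLE$_4$, and call the numbers $s_j=\theta+(j-1)r$, $j\geq1$, the \emph{levels}. A cell of order $j$ is now an $s_j$-domain that lies in a cell $O$ of order $j-1$ and whose closure meets $\partial O$.

By (L1) and (L2), the families of cells have the same law in the two realisations. We therefore use the notation $A(\theta,r)$ and $d(\theta,r)$ in both. The realisations couple different values of $(\theta,r)$ in different ways, and we need both couplings.

\begin{lemma}\label{nested}
In the labelled realisation, suppose that every level of $(\theta',r')$ is a level of $(\theta,r)$. Then every cell of $(\theta',r')$ is a cell of $(\theta,r)$. Hence $A(\theta',r')\subset A(\theta,r)$ and $d(\theta',r')\leq d(\theta,r)$.
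\end{lemma}

\begin{proof}
Let $O'\subset O$ be cells of $(\theta',r')$ of consecutive orders, and suppose that $O$ is a cell of $(\theta,r)$. A point of $\overline{O'}\cap\partial O$ lies on the boundary of every $s$-domain between $O'$ and $O$. So the domains containing $O'$ at the successive intermediate levels are cells of $(\theta,r)$, and so is $O'$.
\end{proof}

\subsection{Splitting the levels}

\begin{prop}\label{super}
Let $k\geq1$, with $kr<1$ and $\theta+(k-1)r<1$. In the labelled realisation, almost surely,
\[d(\theta,r)\geq\sum_{i=0}^{k-1}d(\theta+ir,kr).\]
\end{prop}

\begin{proof}
The levels of the $k$ coarse sets $A(\theta+ir,kr)$ partition those of the fine set $A(\theta,r)$. By Lemma \ref{nested}, each fine loop lies in a loop of each coarse set, so a fine chain induces $k$ coarse chains. It suffices to show that two intersecting fine loops $P,P'$ lie in different coarse loops for at most one $i$.

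Suppose that they do for some $i$. Then some cell $O$ of the $i$-th coarse set contains the interior of exactly one of them, say that of $P'$. Indeed, otherwise the two coarse loops would be loops of one ALE with the same label, and these are disjoint.

The domain $O$ is also a fine cell, of some order $j\geq1$. Take $x\in P\cap P'$. Then $x\in\partial O$, so $P'$ has generation $j+1$. If $P$ has generation larger than $j$, it lies in another fine cell $O''$ of order $j$. Then $x\in\partial O''$, and $P$ has generation $j+1$ as well. In all cases $j+1$ is the larger of the two generations. So the pair $P,P'$ determines the level $s_j$ of $O$, and this level belongs to only one coarse set.
\end{proof}

\section{Distances near the critical line}

\subsection{A uniform exponential tail}
We use the exploration by level lines from the proof of \cite[Claim 4.4]{AS}, and add an estimate on its speed.

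\begin{lemma}\label{arc}
Let $I\subsetneq\partial\D$ be a closed arc of harmonic measure $\omega$ seen from $w$. Let $M$ be the least number of loops in a chain of $A_r$ from $w$ to $I$. Then $\P(M>3k)\leq2(1-r\omega)^k$ for all $k\geq1$.
\end{lemma}

\begin{proof}
Put $D_0=\D$ and $I_0=I$. Given a Jordan domain $D_{n-1}\ni w$ and an arc $I_{n-1}$ of its boundary, draw in $D_{n-1}$ a level line $\gamma_n$ between the endpoints of $I_{n-1}$. For odd $n$, it has boundary value $1-r$ on the side facing $I_{n-1}$ and $-r$ on the other side. For even $n$, these values are $-1$ and $0$. If $w$ is on the side facing $I_{n-1}$, stop and put $N=n$. Otherwise let $D_n$ be the component of $D_{n-1}\setminus\gamma_n$ containing $w$, and let $I_n=\gamma_n\cap\partial D_n$.

The boundary value in $D_n$ is $-r$ on $I_n$ if $n$ is odd, and $0$ in all other cases. So each $\gamma_n$ is an SLE$_4(\rho_1,\rho_2)$ with $\rho_1,\rho_2>-2$, a simple curve that reaches its target \cite{WaWu}.

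Each excursion of $\gamma_n$ away from $I_{n-1}$ lies on a loop of $A_r$. Indeed, in the region between the excursion and $I_{n-1}$, one more level line of the same height closes a loop labelled $1-r$ or $-1$ that contains the whole excursion. In the remaining regions the boundary values lie in $[-1,1-r]$ and change at most twice. So the exploration can be completed to $A_r$ by \cite[Remark 3.4]{AS} and uniqueness. By induction, every point of $\gamma_n$ lies on $I$ or is joined to $I$ by a chain of at most $n$ loops.

At step $N$, the point $w$ is enclosed by arcs of $\gamma_N$ and $I_{N-1}$. Let $g$ be the generation of the loop containing $w$. By \eqref{gen}, a chain of $g$ loops joins $w$ to $\partial\D$, and it must meet one of these two arcs. Hence $M\leq N+g$. Also $\P(g>k)=(1-r)^k$.

The harmonic measure of $I_n$ seen from $w$ in $D_n$ is non-decreasing, so it is at least $\omega$. Before an odd step the boundary values vanish, so after it the harmonic function at $w$ has conditional mean zero. It is at most $1-r$ if we stop, and at most $-r\omega$ otherwise. The conditional probability $p$ of stopping thus satisfies $(1-r)p\geq r\omega(1-p)$, which gives $p\geq r\omega$. So $\P(N>2k)\leq(1-r\omega)^k$.
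\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Fix four disjoint closed arcs of $\partial\D$ in cyclic order. In $A_r$, join $z$ to the first and third by shortest chains, and $w$ to the second and fourth. By planarity, a chain from $z$ meets a chain from $w$. Lemma \ref{arc} then gives the bound for $A_r$.

If $\theta\leq r$, then $a,b\leq1$ and one of them is at most $1-r/2$. So $\Aa_{-a,b}$ is contained in $A_{r/2}(\Gamma)$ or in $A_{r/2}(-\Gamma)$, and its distances are smaller. If $\theta>r$, choose $\theta'\in(0,r]$ congruent to $\theta$ modulo $r$. Then $d(\theta,r)\leq d(\theta',r)$ in the labelled realisation, by Lemma \ref{nested}.
\end{proof}

\subsection{Proof of Theorem \ref{main}(2)}\label{conv}
By symmetry we may assume $b_0\leq1$. Put $\theta_0=1-b_0\in[0,1)$ and $X(\theta,r)=r\,d(\theta,r)$.

In the field realisation, let $Y=\Aa_{-a_0,b_0}$. If $\theta_0>0$, this set is obtained from the ALE $\Aa_{-\theta_0,1-\theta_0}$ by exploring a CLE$_4$ in each component labelled $-\theta_0$. In the labelled realisation, take the $\theta_0$-domains whose closure meets $\partial\D$. Let $Y$ be the closed union of their boundaries and the boundaries of the loops of $\Lambda$ inside them. For $\theta_0=0$ this is the carpet of $\Lambda$. By (L1) and (L2), $Y$ has the same law in both realisations.

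In both realisations,
\begin{equation}\label{toY}
A(\theta,r)\to Y\quad\text{in probability as $\theta\downarrow\theta_0$ and $r\to0$.}
\end{equation}
In the first, this is \eqref{cont}. In the second we have convergence in law and the inclusion $A(\theta,r)\subset Y$. So the distance from any given point to $A(\theta,r)$ converges in $L^1$ to its distance to $Y$, which gives \eqref{toY}.

In the labelled realisation, $X(\theta,r)$ is a function of $Y$ whenever $\theta>\theta_0$. Indeed, the loops of $Y$ that meet $\partial\D$ determine the $\theta_0$-domains used above. All cells of positive order lie in these domains, and there the loops determine the times by (M1).

\subsubsection*{Step 1: a reverse supermartingale}
Work in the labelled realisation. Let $\Theta$ be an independent uniform variable in $(0,1)$, and for large $m$ put
\[\theta_m=\theta_0+(\Theta\bmod2^{-m}),\qquad X_m=X(\theta_m,2^{-m}),\qquad\mathcal G_m=\sigma(Y,\theta_m).\]
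The $\mathcal G_m$ decrease. Given $\mathcal G_{m+1}$, the variable $\theta_m$ equals $\theta_{m+1}$ or $\theta_{m+1}+2^{-m-1}$ with equal probabilities. So Proposition \ref{super} with $k=2$ reads
\[\E[X_m\mid\mathcal G_{m+1}]\leq X_{m+1}.\]
By part (1), $\sup_m\E X_m<\infty$. Hence $X_m$ converges almost surely and in $L^1$. The limit is unchanged when a dyadic rational is added to $\Theta$ modulo $1$, so it is a function $F(Y)$ of $Y$ alone. We record that
\begin{equation}\label{mono}
\E[X_m\mid Y]\uparrow F(Y).
\end{equation}

\subsubsection*{Step 2: arbitrary parameters}
Let $\Phi$ be a continuous function from compact sets to $[0,1]$, and let $\varphi(x)=1-e^{-\alpha x}$ with $\alpha>0$. For $\theta>\theta_0$ put
\[f(\theta,r)=\E\big[\Phi(A(\theta,r))\,\varphi(X(\theta,r))\big].\]
This number is the same in both realisations. By \eqref{toY}, in either of them we may replace $\Phi(A(\theta,r))$ by $\Phi(Y)$ with a vanishing error.

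Let $r<R$ and $k=\lfloor R/r\rfloor$. Write $o(1)$ for errors that vanish as $\theta,\theta'\downarrow\theta_0$, $R\to0$ and $r/R\to0$. We claim that
\[f(\theta,r)\ \geq\ \frac1k\sum_{i<k}f(\theta+ir,kr)-o(1)\ \geq\ \frac1k\sum_{i<k}f(\theta+ir,R)-o(1)\ \geq\ f(\theta',R)-o(1).\]
The first inequality follows in the labelled realisation from Proposition \ref{super} and the concavity of $\varphi$. For the second, use the field realisation. There $A(u,R)\subset A(u,kr)$ for each $u$, so $X(u,kr)\geq\frac{kr}RX(u,R)$, and $\varphi(X(u,kr))\geq\frac{kr}R\varphi(X(u,R))$. The third inequality is Lemma \ref{shift}.

It follows that $\liminf f\geq\limsup f$ as $\theta\downarrow\theta_0$ and $r\to0$. So $f$ has a limit, and by Step 1 this limit is $\E[\Phi(Y)\varphi(F(Y))]$. Using Lemma \ref{shift} once more, we get in the field realisation
\[\E\big[\Phi(Y)\varphi(r\,d_{a,b})\big]\to\E\big[\Phi(Y)\varphi(F(Y))\big]\]
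as $(a,b)\to(a_0,b_0)$ in any way with $a+b<2$. Since $\Phi$ and $\alpha$ are arbitrary, $(Y,r\,d_{a,b})\to(Y,F(Y))$ in law. Lemma \ref{lusin}(2) gives convergence in probability, and part (1) gives convergence in $L^p$.

\subsubsection*{Step 3: the limit is a metric}
Put $\Dl_{a_0,b_0}(z,w)=F(Y)$. Symmetry, the triangle inequality and conformal invariance pass to the limit. If $z,w$ lie in the same loop of $Y$, then $X_m=0$ for all $m$, so $F(Y)=0$. Using points with rational coordinates, we obtain a pseudo-metric on the loops of $Y$.

By \eqref{mono}, $\P(F(Y)=0)\leq\P(X_m=0)$ for all large $m$. It therefore suffices to show that, in the field realisation,
\begin{equation}\label{pos}
\P\big(d_{a,b}(z,w)=0,\ \text{$z$ and $w$ lie in different loops of $Y$}\big)\to0.
\end{equation}
Intersect this event with the event that the loop of $Y$ containing $z$ has label $b_0$. By Lemma \ref{shift} with $\varphi=\mathbf 1_{(0,\infty)}$, we may take $b=b_0$ and $a\uparrow a_0$. The loops of $\Aa_{-a,b_0}$ labelled $b_0$ are then loops of $Y$, and the probability that $z$ lies in one of them tends to $a_0/2$. So, outside an event of vanishing probability, $z$ has the same loop in both sets, and $w$ is not in it. The label $-a_0$ is treated in the same way, with $a=a_0$ and $b\uparrow b_0$. This proves \eqref{pos}. \qed

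\section{Identification with the CLE$_4$ metric}

In this section $\theta_0=0$ and $\Dl=\Dl_{1,1}$. Both $\Dl$ and $\Dd$ are functions of the CLE$_4$ $\Lambda$, so we may compare them in either realisation. Let $\ell_z$ be the loop of $\Lambda$ containing $z$.

\subsection{The upper bound}
We use the labelled realisation.

\begin{lemma}\label{count}
Almost surely, $\Dl(z,w)\leq\operatorname{Var}(T\circ\gamma)$ for every continuous curve $\gamma$ in $\D$ from $\ell_z$ to $\ell_w$ along which $T$ is finite and continuous. Here $\operatorname{Var}$ denotes total variation.
\end{lemma}

\begin{proof}
Let $N(s)$ be the number of times $t$ with $T(\gamma(t))=s$. By Banach's indicatrix theorem, $\int N(s)\,ds=\operatorname{Var}(T\circ\gamma)$. We claim that
\begin{equation}\label{cross}
d(\theta,r)\leq2+\sum_{j\geq1}N(s_j).
\end{equation}
Assume that the sum is finite, and let $J$ be a time interval on which $T\circ\gamma$ avoids the levels. For a cell $O$ of order $j\geq1$, we have $T\geq s_j$ in $O$ and $T\leq s_j$ on $\partial O$. By continuity, $\gamma$ can neither enter nor leave $O$ during $J$. So $\gamma(J)$ lies in some cell and avoids all cells of the next order. It is therefore covered by the loops of the next generation in this cell. These are disjoint, and locally finite in the cell, so $\gamma(J)$ lies in one of them. The loops of consecutive maximal intervals $J$ share a point of $\gamma$. The first and last of them meet the loops containing $z$ and $w$. This proves \eqref{cross}.

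Take $r=2^{-m}$ and integrate \eqref{cross} over $\theta\in(0,r)$. This gives $\E[X_m\mid Y]\leq2r+\operatorname{Var}(T\circ\gamma)$, and we conclude by \eqref{mono}.
\end{proof}

\begin{prop}\label{upper}
Along the curve $\gamma$ from $\ell_z$ to $\ell_w$ given by (M4), the function $T$ is continuous and $\operatorname{Var}(T\circ\gamma)\leq\Dd(z,w)$. Consequently $\Dl\leq\Dd$.
\end{prop}

\begin{proof}
Let $H$ be the set of times $t$ at which $\gamma$ is on a loop $\ell(t)$, and put $\psi(t)=\Dd(\ell_z,\ell(t))$ for $t\in H$. By (M4) and the triangle inequality, $\Dd(\ell(t),\ell(u))=\psi(u)-\psi(t)$ for $t\leq u$ in $H$. The range of $\psi$ is dense in $[0,\Dd(z,w)]$, so $\psi$ extends to a continuous non-decreasing function on $[0,1]$. On an interval disjoint from $H$, both $\psi$ and $\gamma$ are constant, the latter by the statement on dimension. Hence for every $t$ there are $t_n\in H$ with $\gamma(t_n)\to\gamma(t)$ and $\psi(t_n)\to\psi(t)$.

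Let $u\in H$ and $\delta=|\psi(t)-\psi(u)|$. Then $\gamma(t)\in\Bb_\delta(\ell(u))$, so (M2) gives $t_{\ell(u)}\leq T(\gamma(t))+\delta$. By (M2) the map $\ell\mapsto t_\ell$ is $1$-Lipschitz, so lower semicontinuity gives $T(\gamma(t))\leq t_{\ell(u)}+\delta$. Given another time $t'$, let $\psi(u)$ tend to $\psi(t')$. We obtain
\[|T(\gamma(t))-T(\gamma(t'))|\leq|\psi(t)-\psi(t')|.\]
This proves the first statement. The second follows from Lemma \ref{count}.
\end{proof}

\subsection{Chains that enter a subdomain}
We now use the sets $A_r=\Aa_{-1,1-r}$ in the field realisation, with $\Lambda$ the family of loops of $\Aa_{-1,1}$. The loops of $A_r$ labelled $-1$ are loops of $\Lambda$. The aim is to show that a chain entering a subdomain cannot advance faster than the $\Dd$-ball grown from its complement.

Let $W_k$ be the cell of order $k$ of $A_r$ containing $0$, and let $O_\eta$ be the $\eta$-domain of $\Lambda$ containing $0$. Each is the empty set if there is no such domain. We use the Carath\'eodory topology, with $\emptyset$ as an isolated point.

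\begin{lemma}\label{wired}
For $\eta>0$ and $k=\lfloor\eta/r\rfloor$, we have $W_k\to O_\eta$ in probability as $r\to0$.
\end{lemma}

\begin{proof}
In the labelled realisation, $W_k$ is either $O_{kr}$ or empty. These two sets are non-empty with probabilities $(1-r)^k$ and $e^{-kr}$, so they agree with high probability. Also $O_{kr}\to O_\eta$ in probability, by (L1) and because $O_s\uparrow\D$ as $s\downarrow0$. Thus $(A_r,W_k)\to(Y,O_\eta)$ in law, and this remains true in the field realisation. Since $O_\eta$ is a function of $Y$, we conclude by \eqref{toY} and Lemma \ref{lusin}(2).
\end{proof}

Let $\eps(r,\eta)$ be the probability that $O_\eta\neq\emptyset$ and $W_k$ does not contain the image of $\overline B(0,1/2)$ under the conformal map $\D\to O_\eta$ normalised at $0$. By the lemma, $\eps(r,\eta)\to0$ as $r\to0$. Now take a GFF in any simply connected domain $V$, and define $W_k^V(q)$ and $O^V_\eta(q)$ with $q$ in place of $0$. Conformal invariance and the Schwarz lemma give, for every $\rho>0$,
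\begin{equation}\label{unif}
\P\big(B(q,2\rho)\subset O^V_\eta(q),\ B(q,\rho)\not\subset W^V_k(q)\big)\leq\eps(r,\eta).
\end{equation}

Fix a simply connected $U\Subset\D$. The field is a function of $\Lambda$, the independent signs and the independent fields inside the loops. By the restriction property of CLE$_4$ \cite{ShW}, the set $S_U=\Aa_{-1,1}\setminus U^\star$ is therefore a BTLS. It has label $0$ in each component $V$ of $U^\star$, and the loops of $\Lambda$ in $V$ form the CLE$_4$ of $\Gamma^V$.

\begin{lemma}\label{local}
For each component $V$ of $U^\star$, every loop of $A_r(\Gamma^V)$ is contained in a loop of $A_r$. Every loop of $A_r$ contained in $U$ is a loop of $A_r(\Gamma^V)$ for some $V$.
\end{lemma}

\begin{proof}
Lemma \ref{restrict} with $B=S_U$ gives $A_r\subset\hat A\subset\Aa_{-1,1}$. This proves the first claim, and the second for loops labelled $-1$.

Condition on $A_r$ and its labels, and let $P\subset U$ be a loop labelled $1-r$. It contains no loop of $\Lambda$ that leaves $U$, so the labels of $\hat A$ inside $P$ are at most $1-r$. The restriction of $\hat A$ to $P$ is thus a BTLS of $\Gamma^P$ with non-positive harmonic function. Such a set is trivial \cite[Lemma 9]{ASW}: the harmonic function is centred, so it vanishes, and then the Green's function is unchanged. Hence $P$ is a loop of $\hat A$.
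\end{proof}

\begin{prop}\label{enter}
Fix simply connected domains $U'\Subset U\Subset\D$, a disk $B(q,3\rho)\subset U'$ and $\eta>0$. As $r\to0$, the probability that both of the following hold tends to $0$:
\begin{itemize}
\item $B(q,3\rho)\cap\Bb_\eta(U'^c)=\emptyset$;
\item a chain of at most $\eta/r$ loops of $A_r$ joins $U^c$ to $B(q,\rho)$.
\end{itemize}
\end{prop}

\begin{proof}
After discarding its beginning, we may assume that the chain is $P_0,\dots,P_m$, where $P_0$ is the only loop not contained in $U$. We distinguish two cases according to the label of $P_0$.

\emph{The label is $-1$.} We prove the more precise bound
\begin{equation}\label{minus}
\P\big(B(q,2\rho)\cap\Bb_\eta(U^c)=\emptyset\text{ and such a chain exists with $P_0$ labelled $-1$}\big)\leq\eps(r,\eta).
\end{equation}
On this event, \eqref{loc} gives $B(q,2\rho)\subset O_\eta^V(q)$ for a component $V$ of $U^\star$. By \eqref{unif}, it suffices to show that $B(q,\rho)\not\subset W^V_k(q)$, where $k=\lfloor\eta/r\rfloor$.

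The loop $P_0$ belongs to $\Lambda$, so it is disjoint from $V$. Let $P_i$ be the last loop of the chain not contained in $V$. It meets $V$, so $i\geq1$. By Lemma \ref{local}, $P_i,\dots,P_m$ is a chain of $A_r(\Gamma^V)$ that starts at $\partial V$. It has at most $k$ loops, so $P_m$ has generation at most $k$ by \eqref{gen}. Hence $P_m$ does not meet $W_k^V(q)$, although it meets $B(q,\rho)$. This proves \eqref{minus}. The same bound holds in any simply connected ambient domain.

\emph{The label is $1-r$.} The point is that $P_0$ is then a CLE$_4$ loop of another field. Let $O$ be the component containing $0$ of $\D\setminus\Aa_{-r,1-r}$. With high probability it has label $-r$ and contains $\overline U$. In that case all loops of the chain lie in $\overline O$. The restriction of $A_r$ to $O$ is $A_r(-\Gamma^O)$, and $P_0$ has label $-1$ in this set.

We can thus apply \eqref{minus} to $-\Gamma^O$, conditionally on $O$. It remains to check that its first condition holds for the CLE$_4$ of $\Gamma^O$. Let $\phi:O\to\D$ be the normalised conformal map. By \eqref{fields} and Lemma \ref{lusin}(1), with high probability the event $B(q,3\rho)\cap\Bb_\eta(U'^c)=\emptyset$ holds for $\Gamma^O\circ\phi^{-1}$ if it holds for $\Gamma$. With high probability we also have $\phi(U)\supset U'$ and $\phi(B(q,2\rho))\subset B(q,3\rho)$. The required condition follows by conformal invariance.
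\end{proof}

\subsection{Approximating the complement of a ball}
We want to apply Proposition \ref{enter} in the complement of a metric ball. Consider the connected unions of closed dyadic squares of a common size that include all the squares meeting $\C\setminus\D$. Let $\Uu$ be the family of the components of their complements. This is a countable family of simply connected domains $U\Subset\D$.

\begin{lemma}\label{approx}
Fix $t,\eta>0$ and $U_0\in\Uu$, and put $K=U_0^c\cup\Bb_t(\ell_z)$. Almost surely on the event that $K$ is connected, for every $y\in\D\setminus\Bb_\eta(K)$ there are $U'\Subset U$ in $\Uu$ with $\overline U\cap K=\emptyset$ and $y\notin\Bb_\eta(U'^c)$.
\end{lemma}

\begin{proof}
Fix a point $q$ with rational coordinates. It suffices to treat the points $y$ in the component of $\D\setminus\Bb_\eta(K)$ containing $q$, when there is one.

Let $W$ be the component of $\D\setminus K$ containing $q$. For $n\geq1$, remove from the plane the closed dyadic squares of side $2^{-n}$ that meet $K\cup(\C\setminus\D)$, and let $U_n$ be the component of $q$ in what remains. When $K$ is connected, $U_n\in\Uu$ for large $n$, with $U_n\Subset W$ and $U_n\uparrow W$. Let $V_n$ and $V$ be the components of $U_n^\star$ and $W^\star$ containing $q$. A compact subset of $V$, together with all the loops that it meets, is a compact subset of $W$. Hence $V_n\uparrow V$.

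For $U\in\Uu$, on the event $\{U_n=U\}$ the ball $\Bb_t(\ell_z)$ has not reached $\overline U$. So this event, and the set $K$ on it, are determined by the conditioning in (M3) for $U$. Let $\Lambda_n$ be the image of the loops in $V_n$ under the conformal map $V_n\to\D$ normalised at $q$. If $K$ is not connected or $V_n$ is not defined, let $\Lambda_n$ be a fixed independent CLE$_4$ instead. By (M3), each $\Lambda_n$ is a CLE$_4$. Their carpets converge almost surely to that of the ensemble defined in the same way from $V$, which is therefore a CLE$_4$ too. By Lemma \ref{lusin}(1), almost surely along a subsequence,
\[t_\ell^{V_n}\to t_\ell^V\ \text{ for every loop }\ell\subset V,\qquad O_\eta^{V_n}(q)\to O^V_\eta(q).\]

By \eqref{loc}, $t^{V_n}_\ell=\Dd(\ell,U_n^c)$. This increases to $\Dd(\ell,K)$, because balls are compact, connected and right-continuous. Hence $t_\ell^V=\Dd(\ell,K)$. Since $\partial V\subset\Bb_\eta(K)$, the component of $\D\setminus\Bb_\eta(K)$ containing $q$ is $O_\eta^V(q)$. Each of its points $y$ lies in $O_\eta^{V_n}(q)$ for some $n$, and then $y\notin\Bb_\eta(U_n^c)$. Take $U'=U_n$, and $U=U_{n'}$ with $n'$ large.
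\end{proof}

\subsection{The lower bound}
We first treat chains that stay away from $\partial\D$.

\begin{prop}\label{lower}
Let $U_*\Subset\D$ be a disk centred at $0$. Almost surely, if $0$, $z$ and $w$ lie in the same component $V$ of $U_*^\star$, then $\Dl(\Gamma^V;z,w)\geq\Dd(z,w)$.
\end{prop}

\begin{proof}
Put $L=\Dl(\Gamma^V;z,w)$. By Theorem \ref{main}(2), Borel--Cantelli and a diagonal argument, there is a sequence $r_n\to0$ along which two things hold almost surely. First, the rescaled distance from $z$ to $w$ in $A_{r_n}(\Gamma^V)$ tends to $L$. Second, for all $U'\Subset U$ in $\Uu$ and all rational $q,\rho,\eta$, the event of Proposition \ref{enter} occurs only finitely often. We also assume the conclusion of Lemma \ref{approx} for all $U_0\in\Uu$ and all rational $t,\eta$.

\emph{A limiting path.} Let $P^n_0,P^n_1,\dots$ be a shortest chain from $z$ to $w$ in $A_{r_n}(\Gamma^V)$. Along a further subsequence, the sets $\bigcup_j\{jr_n\}\times P_j^n$ converge in the Hausdorff distance to a compact set $E\subset[0,L]\times\overline{U_*}$. Its slices $E_s$, $0\leq s\leq L$, are non-empty, with $z\in E_0$ and $w\in E_L$. Each $P^n_j$ is contained in a loop of $A_{r_n}$, by Lemma \ref{local}. The choice of $r_n$ therefore gives, for $U'\Subset U$ in $\Uu$ and rational $\eta>0$,
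\begin{equation}\label{key}
x\in E_s\setminus\overline U\ \text{ and }\ y\in E_{s'}\setminus\Bb_\eta(U'^c)\quad\Longrightarrow\quad|s-s'|\geq\eta.
\end{equation}

For $x\in\D$, let $\langle x\rangle$ be the loop of $\Lambda$ containing $x$, or $\{x\}$ if there is none. This set has arbitrarily small neighbourhoods $U$ in $\Uu$. For each of them $\langle x\rangle\subset U^\star$, so by the remark after \eqref{loc},
\begin{equation}\label{small}
\langle x\rangle\cap\Bb_\eta(U^c)=\emptyset\quad\text{for all small $\eta>0$.}
\end{equation}
We deduce that $E_s\subset\langle x\rangle$ whenever $x\in E_s$. Indeed, if $y\in E_s\setminus\langle x\rangle$, then $x\notin\langle y\rangle$. Small neighbourhoods $U'\Subset U$ of $\langle y\rangle$ then contradict \eqref{key} with $s'=s$.

\emph{The path does not outrun the ball around $\ell_z$.} Fix $\tau>0$ and let
\[Z=\{s\in[0,L]:E_s\cap\Bb_{s+\tau}(\ell_z)\neq\emptyset\}.\]
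This set contains $0$, and it is closed by compactness and right-continuity. Let $s=\max Z$, choose $x\in E_s\cap\Bb_{s+\tau}(\ell_z)$, and suppose that $s<L$.

By (M4), $\Bb_\tau(\ell_z)$ contains at least two loops. So we can choose $U_0\in\Uu$ with $\langle x\rangle\subset U_0$ and $\Bb_\tau(\ell_z)\not\subset U_0$. By \eqref{small}, $E_s$ is disjoint from $\Bb_{\eta_0}(U_0^c)$ for some $\eta_0>0$. As $E$ is compact, the same is true of $E_{s'}$ for some $s'$ with $s<s'<\min(L,s+\eta_0)$. Pick $y\in E_{s'}$.

Take rational numbers $t>s+\tau$ and $\eta\in(s'-s,\eta_0)$. The set $K=U_0^c\cup\Bb_t(\ell_z)$ is connected and contains $x$. If $y$ were outside $\Bb_\eta(K)$, Lemma \ref{approx} and \eqref{key} would give $s'-s\geq\eta$. So, using (M2) for the inclusion,
\[y\in\Bb_\eta(K)\subset\Bb_\eta(U_0^c)\cup\Bb_{t+\eta}(\ell_z).\]
Since $y\notin\Bb_\eta(U_0^c)$, we have $y\in\Bb_{t+\eta}(\ell_z)$. Letting $t\downarrow s+\tau$ and $\eta\downarrow s'-s$ shows that $s'\in Z$, a contradiction.

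Thus $L\in Z$. As $E_L\subset\langle w\rangle=\ell_w$, the ball $\Bb_{L+\tau}(\ell_z)$ meets $\ell_w$. Hence $\Dd(z,w)\leq L+\tau$, and $\tau$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3) and Corollary \ref{formula}]
Let the disks $U_*$ increase to $\D$ along a sequence. The components $V$ containing $0$ then increase to $\D$. By \eqref{fields}, Lemma \ref{lusin}(1) and conformal invariance, $\Dl(\Gamma^V;z,w)\to\Dl(z,w)$ in probability. So Proposition \ref{lower} gives $\Dl\geq\Dd$, and Proposition \ref{upper} gives equality. The corollary now follows from Lemma \ref{count} and Proposition \ref{upper}, applied to all $z,w$ with rational coordinates.
\end{proof}

\begin{rem}\label{other}
Let $b_0<1$, and let $O$ be a component labelled $b_0-1$ of $\D\setminus\Aa_{b_0-1,b_0}$. The loops of $\Aa_{-a_0,b_0}$ in $O$ form a CLE$_4$, and for any two of them
\[\min\big(\Dd^O(\ell,\ell'),\,t_\ell^O+t^O_{\ell'}\big)\leq\Dl_{a_0,b_0}(\ell,\ell')\leq\Dd^O(\ell,\ell').\]
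To see this, keep $b=b_0$, so that $O$ is a cell carrying a copy of $A_r$. Theorem \ref{main}(3) applies to the chains that stay in $O$. The length of a chain that leaves $O$ is bounded below by \eqref{gen} and Lemma \ref{wired}.
\end{rem}

\end{document}
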